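\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\pa}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lam}{\lambda}
\newcommand{\E}{\mathcal E}
\newcommand{\Err}{\mathcal R}
\newcommand{\W}{\mathcal W}
\newcommand{\step}[1]{\medskip\noindent{\bf step #1}\ }
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Type II blow up in the whole supercritical range]{Type II blow up for the focusing NLS\\ in the whole energy supercritical range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

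\begin{abstract}
For every dimension $d\ge3$ and every real power $p>\frac{d+2}{d-2}$, we construct radial solutions of
$$i\pa_tu+\Delta u+u|u|^{p-1}=0$$
with data in $H^\infty$ which blow up in finite time by concentration of the ground state, while all Sobolev norms below scaling stay bounded. Such solutions were known for $d\ge11$ and odd $p$ above the Joseph--Lundgren exponent, under nonresonance conditions. The concentration scale can be prescribed. Every regular enough law vanishing to infinite order at the blow up time is realized by $H^\infty$ data, and every power law $(T-t)^\nu$ with $\nu$ large is realized with arbitrarily high finite regularity. The proof treats the radius as an evolution variable to build an approximate solution, and corrects it with a Carleman estimate which tolerates the infinitely many unstable modes of the ground state.
\end{abstract}

\maketitle

\section{Introduction}

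\subsection{The NLS problem}
We are interested in singularity formation for
\begin{equation}\label{nls}
i\pa_tu+\Delta u+f(u)=0,\qquad f(u)=u|u|^{p-1},\qquad u_{|t=0}=u_0,\qquad x\in\R^d.
\end{equation}
The flow preserves mass and energy. It commutes with the rescaling $u\mapsto\lam^{-m}u(t/\lam^2,x/\lam)$, where $m=\frac2{p-1}$, and the corresponding Sobolev exponent is $s_c=\frac d2-m$. Throughout the paper,
\begin{equation}\label{range}
d\ge3,\qquad p>\frac{d+2}{d-2},\qquad\text{that is}\qquad s_c>1.
\end{equation}
Since $f$ is locally Lipschitz, solutions which are continuous in $H^s$ for some $s>\frac d2$ are determined by their data. Two radial stationary solutions play a role: the ground state $Q$ and the singular solution $R$,
$$\Delta Q+Q^p=0,\quad Q(0)=1,\qquad\qquad R(r)=c_\infty r^{-m},\quad c_\infty^{p-1}=m(d-2-m).$$

\subsection{Type II blow up and the Joseph--Lundgren exponent}
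The way $Q$ approaches $R$ at infinity depends on the sign of
$${\rm Discr}=(d-2)^2-4pc_\infty^{p-1}.$$
This number is positive exactly when $d\ge11$ and $p>p_{JL}=1+\frac4{d-4-2\sqrt{d-1}}$. In that case $Q<R$ and the linearized energy is positive. When ${\rm Discr}<0$, which is always the case for $d\le10$, $Q$ oscillates around $R$ and $-\Delta-pQ^{p-1}$ has infinitely many negative eigenvalues.

For the radial heat equation $\pa_tu=\Delta u+u^p$, this threshold decides whether blow up can be faster than self similar. Such type II solutions exist for $p>p_{JL}$, with quantized rates \cite{HV,Mi}. They are excluded for $\frac{d+2}{d-2}<p<p_{JL}$ under mild assumptions on the data \cite{MM}.

For \eqref{nls}, type II blow up was discovered by Merle, Rapha\"el and Rodnianski \cite{MRR}. They assume that $d\ge11$, that $p>p_{JL}$ is an odd integer, that ${\rm Discr}>4$, and three nonresonance conditions. They obtain smooth solutions which concentrate $Q$ at the scale $\lam\sim(T-t)^{\ell/\alpha}$ for each integer $\ell>\frac\alpha2$, where $\alpha=\frac12(d-2-\sqrt{\rm Discr})-m$. Collot \cite{Co} proved the analogous result for the wave equation. Recently Li \cite{Li1} obtained a continuum of power laws for \eqref{nls} with finite regularity, again for $d\ge11$ and odd $p>p_{JL}$ and under a nonresonance condition, and then multi-bubble solutions in large dimensions \cite{Li2}. These constructions rely on the positivity of the linearized energy. For $p=5$ there are also solutions concentrating on a sphere \cite{RS}, but their subcritical norms are unbounded. To our knowledge, no solution of \eqref{nls} concentrating $Q$ was known for $d\le10$, for $p\le p_{JL}$, or for $p$ not an odd integer.

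\subsection{Statement of the result}
We show that for the Schr\"odinger equation the Joseph--Lundgren exponent is no obstruction to type II blow up, and that the rate can be prescribed.

\begin{definition}[Admissible laws]\label{deflaw}
Let $\nu\ge1$. A smooth function $\lam:(0,t_0]\to(0,1)$ with $\lam'>0$ and $\lam(0^+)=0$ is \emph{$\nu$-admissible} if
\begin{equation}\label{law}
\Big|\Big(\frac{\lam}{\lam'}\Big)'\Big|\le1\qquad\text{and}\qquad|\pa_t^j\log\lam|\le C_j\lam^{-j/\nu}\quad\text{for all }j\ge1.
\end{equation}
It is \emph{flat} if it is $\nu$-admissible for every $\nu$.
\end{definition}

For $t_0$ small, $t^\nu$ is $\nu$-admissible, and $e^{-|\log t|^2}$, $e^{-1/t}$, $\exp(-e^{1/t})$ are flat.

\begin{theorem}[Type II blow up for all supercritical powers]\label{main}
Let $d\ge3$, let $p>\frac{d+2}{d-2}$ be real, and let $s_+>\frac d2$ be an integer. There is $\nu_0=\nu_0(d,p,s_+)$ with the following property. For every $\nu_0$-admissible law $\lam$, there exist $T>0$ and a radial solution $u\in\mathcal C([0,T),H^{s_+})$ of \eqref{nls} of the form
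$$u(t,x)=\frac{e^{i\gamma(t)}}{\lam(T-t)^{m}}\,(Q+\varepsilon)\Big(t,\frac x{\lam(T-t)}\Big)$$
such that, as $t\uparrow T$:

\smallskip\noindent{\em (i) Blow up speed:} $\|u(t)\|_{L^\infty}=(1+o(1))\,\lam(T-t)^{-m}$.

\smallskip\noindent{\em (ii) Phase:} $\gamma(t)$ has a finite limit.

\smallskip\noindent{\em (iii) Above scaling:} $\|\varepsilon(t)\|_{\dot H^s}\to0$ for all $s_c<s\le s_+$.

\smallskip\noindent{\em (iv) Below scaling:} $\|u(t)\|_{H^s}$ stays bounded for all $0\le s<s_c$.

\smallskip\noindent{\em (v) Critical norm:} $\|u(t)\|_{\dot H^{s_c}}=C_*\sqrt{|\log\lam(T-t)|}+O(1)$, with $C_*=C_*(d,p)>0$.

\smallskip\noindent If $\lam$ is flat, a single solution has these properties for all $s_+$. In particular $u_0\in H^\infty(\R^d)$.
\end{theorem}

\noindent{\it Comments on Theorem \ref{main}}

\medskip\noindent{\it 1. On the range of $d$ and $p$.} The only assumption is \eqref{range}. The theorem covers the septic equation in $\R^3$, the quintic equation in $\R^4$, the cubic equation in $\R^5$, the endpoint $p=p_{JL}$, and the resonant cases left aside in \cite{MRR,Li1}. Our solutions do not vanish, which is why they can be smooth when $f$ is not.

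\medskip\noindent{\it 2. On the rates.} Every law $(T-t)^\nu$ with $\nu\ge\nu_0$ occurs. Blow up from $H^\infty$ data can also be arbitrarily fast. Indeed, let $1\le\nu_j\uparrow\infty$ and define $\lam$ by $t=\sum_{j\ge1}2^{-j}\lam^{1/\nu_j}$. Then $\sigma=\lam/\lam'$ satisfies $|(\lam\pa_\lam)^i\sigma|\le\sigma$ and $\sigma\gtrsim_j\lam^{1/\nu_j}$. So $\lam$ is flat, and $\lam(2^{-j-1})\le2^{-\nu_j}$. In particular the quantized rates of \cite{MRR} are not the only rates of smooth radial solutions concentrating one ground state. For the energy critical wave equation, Kadar \cite{Ka} obtained smooth nonquantized blow up by using several solitons.

\medskip\noindent{\it 3. What is not proved.} At a fixed polynomial rate we obtain only finite regularity. We do not estimate $\nu_0$, and we do not study stability. Thus, under the assumptions of \cite{MRR} or \cite{Li1}, Theorem \ref{main} does not recover the smoothness and finite codimensional stability of the quantized regimes of \cite{MRR}, nor the explicit range of $\nu$ in \cite{Li1}.

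\medskip\noindent{\bf Notations.} We reverse time, so that blow up occurs as $t\downarrow0$, and write $\lam=\lam(t)$. We set
\begin{gather*}
n=2s_c>2,\qquad q=\tfrac{n-1}2,\qquad c=c_\infty^{p-1},\qquad K=(p-1)c,\qquad\Delta_n=\pa_r^2+\tfrac{n-1}r\pa_r,\\
r=|x|,\qquad y=r/\lam,\qquad\rho=\sqrt{r^2+\lam^2},\qquad\sigma=\lam/\lam',\qquad Q_\lam=\lam^{-m}Q(y),\\
L_+=-\Delta-pQ_\lam^{p-1},\qquad L_-=-\Delta-Q_\lam^{p-1}.
\end{gather*}
By \eqref{law}, $\lam^{1/\nu}\lesssim\sigma\le t$. All functions are radial. We denote by $\la\cdot,\cdot\ra$ the real scalar product of $L^2(\R^d)$, by $\|\cdot\|$ its norm, and by $f'$ the real differential of $f$. We set $\la a\ra=\sqrt{1+|a|^2}$ and fix a smooth even cutoff $0\le\chi\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

Multiplicative constants may depend on the law $\lam$, but exponents do not. A sequence of statements indexed by $k\in\mathbb N$ holds \emph{to all orders} if the $k$-th one holds as soon as $\nu\ge\nu(k,d,p)$. For a flat law they are then all true. We write $F=O(\lam^\infty)$ if, to all orders, $|\pa_t^j\nabla^lF|\lesssim\lam^k$ for $j+l\le k$.

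\subsection{Strategy of the proof}
The general scheme is to prescribe the rate, to build an approximate solution, and to correct it starting from the singular time. It goes back to Krieger, Schlag and Tataru \cite{KST}, and was used for Schr\"odinger equations in \cite{Pe,Li1}. We carry out both steps differently.

\medskip\noindent\underline{\emph{(i) The outer problem}}. Formally, a radial solution is determined by its value $\lam^{-m}e^{i\theta}$ at the origin, through integration in $r$. This is the point of view of spatial dynamics \cite{Ki} and of the flatness method in control theory \cite{MRo}. Outside the core, $u$ is close to $R$. At each time frequency, the linearization around $R$ has four solutions, and exactly one of them grows exponentially in $r$. The phase $\theta(t)$ alone suffices to cancel this mode. Hence $\lam(t)$ remains free, whether or not the tail of $Q$ oscillates. For noninteger powers we work near a nonvanishing background, following Cazenave and Naumkin \cite{CN}.

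\medskip\noindent\underline{\emph{(ii) The core}}. For $r\lesssim\sqrt\lam$ we solve the equation up to $O(\lam^\infty)$ by iteration, with a given phase. The effect of the core on the outer problem is represented by a small source term, and a fixed point argument makes the two phases agree.

\medskip\noindent\underline{\emph{(iii) The Carleman estimate}}. When ${\rm Discr}<0$, the linearized flow has infinitely many unstable modes, with growth rates $\mu_j\lam^{-2}$. One cannot expect to solve it forward from $t=0$ with polynomial losses. However, as $t\downarrow0$, each of these rates overtakes the rate $N\lam'/\lam$ of the weight $\lam^N$, and the direction of this crossing is the one that permits a right inverse. We express this by a Carleman estimate, in the spirit of \cite[Chapter VIII]{Ho}. The main multiplier is of the mixed energy/Morawetz type used in \cite{RR,MRR}. Duality and local smoothing then give the exact solution.

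\medskip Section \ref{secground} collects facts on $Q$. Sections \ref{secouter}, \ref{secapp} and \ref{seccarl} treat (i), (ii) and (iii), and Section \ref{secend} concludes.

\section{The ground state and the linearized operators}\label{secground}

\begin{lemma}[Structure of the ground state]\label{lemQ}
$Q$ is positive and decreasing, and there is $\beta\in(0,\frac14]$ such that
\begin{equation}\label{tail}
|(y\pa_y)^j(Q/R-1)|\lesssim y^{-4\beta}\qquad\text{for }y\ge1,\ j\ge0.
\end{equation}
Moreover $\la L_-\phi,\phi\ra\gtrsim\|\nabla\phi\|^2$. If ${\rm Discr}>0$, then also $\la L_+\phi,\phi\ra\gtrsim\|\nabla\phi\|^2$.
\end{lemma}

\begin{proof}
It is classical \cite{JL,Wa} that $Q$ is positive and decreasing, that $Q/R\to1$ at infinity, and that $Q<R$ if ${\rm Discr}>0$. The last fact and Hardy's inequality give the bound on $L_+$. As a function of $\log y$, $v=Q/R$ solves $v''+(n-2)v'+c(v^p-v)=0$. The roots of $z^2+(n-2)z+K$ have negative real parts, so the equilibrium $v=1$ is exponentially stable. This gives \eqref{tail}.

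For $L_-$ we may take $\lam=1$. Then $\la L_-\phi,\phi\ra=\int Q^2|\nabla(\phi/Q)|^2$ and $Q\approx\la x\ra^{-m}$. Since
$${\rm div}\big(\la x\ra^{-2m}r^{-2}x\big)\ge(n-2)\la x\ra^{-2m}r^{-2},$$
Hardy's inequality holds with the weight $Q^2$, and $\|\phi/r\|^2\lesssim\la L_-\phi,\phi\ra$. We conclude with $Q^{p-1}\lesssim r^{-2}$.
\end{proof}

We fix this $\beta$ from now on. Let
$$\mathcal A_\lam h=\Delta h+2\nabla\log Q_\lam\cdot\nabla h+(p-1)Q_\lam^{p-1}\Re h,$$
and let $\mathcal A_\lam^{-1}g$ denote the smooth radial solution of $\mathcal A_\lam h=g$ with $h(0)=0$.

\begin{lemma}[Integration from the origin]\label{lemvolterra}
(i) If $|e|+|r\pa_re|=O(r^\beta)$ on an interval $(0,r_1]$, then on this interval, uniformly in $r_1$,
$$\sup r^{-\beta}(|e|+|r\pa_re|)\lesssim\sup r^{2-\beta}|\Delta_ne+Kr^{-2}\Re e|.$$
(ii) On any ball $\{r\le r_1\}$ with $r_1\ge\lam$, uniformly in $r_1$ and $\lam$,
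$$\sup\rho^{l-2}|\nabla^l\mathcal A_\lam^{-1}g|\lesssim\sum_{i\le l}\sup\rho^i|\nabla^ig|.$$
\end{lemma}

\begin{proof}
In the variable $\log r$, the operator $r^2\Delta_n+K\Re$ has constant coefficients. Its characteristic roots are $0$ and $2-n$ for the imaginary part, and they have negative real parts for the real part. So its propagator, acting on $(e,r\pa_re)$, is bounded in the direction of increasing $r$. Duhamel's formula gives (i).

For (ii), take $\lam=1$. On the unit ball the estimate is the usual one for a radial elliptic equation. For $r\ge1$, \eqref{tail} shows that $r^2\mathcal A_1$ differs from $r^2\Delta_n+K\Re$ by coefficients which are integrable for $dr/r$. By Gronwall's lemma its propagator is still bounded. This gives $l=0,1$, and the equation gives the higher derivatives.
\end{proof}

\section{The outer problem}\label{secouter}

The law $\lam$ plays no role in this section. The substitution $u=Rv$ turns \eqref{nls} into
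$$\mathcal Q(v):=i\pa_tv+\Delta_nv+cr^{-2}(f(v)-v)=0,$$
whose linearization at $v=1$ is
$$P_0w=i\pa_tw+\Delta_nw+Kr^{-2}\Re w.$$
We solve these equations for $t\in\R$ and $r>0$, with the boundary condition $w(t,0)\in i\R$.

\subsection{Function spaces}
For $\varphi(t)=\int e^{i\omega t}\hat\varphi(\omega)d\omega$ and $r\ge0$, let
$$\|\varphi\|_{\mathbb A}=\int|\hat\varphi|\,d\omega,\qquad\|\varphi\|_r=\int\la\omega\ra^3\big\la r\la\omega\ra^{1/2}\big\ra^{q-1+\beta}|\hat\varphi|\,d\omega.$$
Since $q>\frac12$, the weight increases with $|\omega|$. It is doubling, uniformly in $r$. Therefore
\begin{equation}\label{algebra}
\|\varphi_1\cdots\varphi_j\|_r\le j^C\sum_i\|\varphi_i\|_r\prod_{l\ne i}\|\varphi_l\|_{\mathbb A}.
\end{equation}
Let $J=d+5$. We have
\begin{equation}\label{embed}
\la r\ra^{q-1+\beta}\|\varphi\|_{\mathbb A}\lesssim\|\varphi\|_r,\qquad\|\varphi\|_r\lesssim\la r\ra^{q-1+\beta}\|\varphi\|_{\mathcal C^J}\quad\text{if }{\rm supp}\,\varphi\subset[-4,4].
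\end{equation}
In particular, multiplication by a $\mathcal C^J$ function supported in $[-4,4]$ is bounded for $\|\cdot\|_r$, uniformly in $r$. Sources are measured by
$$\|g\|_Y=\int_0^\infty r^{1-\beta}\la r\ra^{3/4}\|g(\cdot,r)\|_r\,dr.$$
Solutions are taken in the space $X$ of functions $w$ with $w(t,0)=i\theta(t)$, $\theta$ real, and
\begin{align*}
\|w\|_X={}&\|\theta\|_0+\sup_{r\le1}r^{-\beta}\big(\|\Re w\|_r+\|r\pa_rw\|_r\big)+\sup_{r\ge1}r^{1-\beta}\big(\|w\|_r+\|\pa_rw\|_r\big)\\
&+\sup_{r\ge1,\ t\in\R}\la t\ra^{-1}r^{q+3/4}\big(|w|+|\pa_tw|\big)<\infty.
\end{align*}
Note that $\|\theta\|_{\mathcal C^1}\lesssim\|w\|_X$, and that $|w-i\theta|+|r\pa_rw|\lesssim r^\beta\|w\|_X$ for $r\le1$.

Let $\eta=\chi(t)$, and let $\Pi$ be the Fourier multiplier in time with symbol $\chi(\omega/\omega_0)$. By \eqref{embed}, $\|\Pi\eta\|_{Y\to Y}\lesssim\omega_0$. We fix $\omega_0>0$ so small that this norm is at most $\frac12$.

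\subsection{Inverting $P_0$}

\begin{lemma}[Inversion with a free phase]\label{lemG}
There is a real linear operator $G$, commuting with time translations, such that $P_0Gg=(1-\Pi)g$ and
$$\|Gg\|_X\lesssim\|g\|_Y+\|tg\|_Y.$$
\end{lemma}

\begin{proof}
\step1 Reduction to an ODE. Write $(1-\Pi)g=g_1+ig_2$ and $w=a+ib$. By conjugation it suffices to consider frequencies $\omega=\xi^2\ge\omega_0$. Set $z=\xi r$, $\hat a=iA(z)$, $\hat b=B(z)$ and $F=\xi^{-2}(-i\hat g_1,\hat g_2)$. The equation for $\Theta=(A,B)$ is
\begin{equation}\label{ode}
(\Delta_n+Kz^{-2})A-B=F_1,\qquad\Delta_nB-A=F_2.
\end{equation}

\step2 Homogeneous solutions. The function $z^q\Theta$ solves a system with constant coefficients up to $O(z^{-2})$, with characteristic roots $\mu\in\{\pm1,\pm i\}$. By the standard asymptotic theory \cite[Chapter 5]{CL}, there is a basis of solutions with
$$(\Theta_\mu,\Theta_\mu')=z^{-q}e^{\mu z}\big((e_\mu,\mu e_\mu)+O(z^{-1})\big),\qquad e_\mu\ne0,\qquad z\to\infty.$$
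There is also an entire solution $A=\sum_{j\ge0}a_jz^{4j+2}$, $B=\sum_{j\ge0}b_jz^{4j}$, given by
$$b_0=1,\qquad a_j=\frac{b_j}{(4j+2)(4j+n)+K},\qquad b_{j+1}=\frac{a_j}{(4j+4)(4j+n+2)}.$$
Its coefficients are positive, so $B\ge1$. Hence it is not in the span of $\Theta_{-1}$ and $\Theta_{\pm i}$, which tend to $0$. We may therefore take this entire solution as $\Theta_1$.

\step3 Green's function. Let $\mathcal K(z,z')=\sum_\mu\Theta_\mu(z)c_\mu(z')$ be the kernel given by variation of constants. On $(0,1]$ the coupling in \eqref{ode} is an integrable perturbation in the variable $\log z$. As in Lemma \ref{lemvolterra}, the forward propagator is bounded, so $|\mathcal K|+|z\pa_z\mathcal K|\lesssim z'$ for $z'\le z\le1$. Inverting the fundamental matrix at both ends, and using the adjoint system for the derivative, we get
\begin{equation}\label{cmu}
|c_\mu(z)|+\frac z{\la z\ra}|c_\mu'(z)|\lesssim z\la z\ra^{q-1}e^{-z\Re\mu}.
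\end{equation}
We solve \eqref{ode} by
\begin{align*}
\Theta(z)&=\int_0^z\mathcal K(z,z')F(z')dz'-\Theta_1(z)\int_0^\infty c_1F\\
&=\sum_{\mu\ne1}\Theta_\mu(z)\int_0^zc_\mu F-\Theta_1(z)\int_z^\infty c_1F.
\end{align*}
Let
$$I=\int z^{1-\beta}\la z\ra^{q-1+\beta}|F|dz\lesssim\xi^{-\beta}\int r^{1-\beta}\la\xi r\ra^{q-1+\beta}(|\hat g_1|+|\hat g_2|)dr.$$
The first formula gives $|B(0)|\lesssim I$ and $|A|+|z\Theta'|\lesssim z^\beta I$ for $z\le1$. The second gives $|\Theta|+|\Theta'|\lesssim z^{-q}I$ for $z\ge1$. Integration in $\omega$ bounds the first three terms of $\|w\|_X$ by $\|g\|_Y$.

\step4 Pointwise decay. Let $r\ge1$, and split the source according to its radius $r'$. By step 3, the part $r'\ge r/2$ contributes $O(r^{-q-3/4}\|g\|_Y)$, thanks to the weight $\la r'\ra^{3/4}$ in $Y$. For $r'\le r/2$, the term $\mu=-1$ gains a factor $e^{-\xi r/2}\lesssim r^{-1}$. The terms $\mu=\pm i$ are integrals in $r'$ of expressions
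$$\int e^{i\xi^2t}\,\Theta_{\pm i}(\xi r)\,c_{\pm i}(\xi r')\,\hat g_j(\xi^2,r')\,d\xi.$$
We integrate by parts once against the factor $e^{\pm i\xi r}$ contained in $\Theta_{\pm i}$. By \eqref{cmu}, this gains $\xi\la t\ra\la r'\ra/r\lesssim\xi\la t\ra(\la r'\ra/r)^{3/4}$, and may replace $g$ by $tg$. A time derivative costs $\xi^2$. These powers of $\xi$ are absorbed by the weight $\la\omega\ra^3$, which bounds the last term of $\|w\|_X$.
\end{proof}

Set $G_0=G\eta(1-\Pi\eta)^{-1}$, which is bounded from $Y$ to $X$. If $\tilde g=(1-\Pi\eta)^{-1}g$, then $(1-\Pi)\eta\tilde g=g-(1-\eta)\tilde g$. Hence
\begin{equation}\label{G0}
P_0G_0g=g\qquad\text{for }|t|\le1.
\end{equation}

\subsection{The nonlinear problem}
To obtain finite mass, we let the background decay beyond a large radius $r_0\ge2$. Fix a smooth function $V_1>0$, equal to $1$ on $[0,1]$ and to $r^{-q-3/4}$ for $r\ge2$. Let
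$$V(r)=V_1(r/r_0),\qquad v_0=V(1+\zeta_0),\qquad\zeta_0=\sum_{j=1}^{J+1}t^j\zeta_j(r).$$
The $\zeta_j$ are determined one after the other by requiring that $E=\mathcal Q(v_0)$ be $O(t^{J+1})$. They vanish for $r\le r_0$ and satisfy $|\pa_r^l\zeta_j|\lesssim r^{-2j-l}$ uniformly in $r_0$. For $r_0$ large and $|t|\le4$, we thus have $|\zeta_0|\le\frac14$. Moreover $E$ is supported in $r\ge r_0$, and $|\pa_t^jE|\lesssim|t|^{(J+1-j)_+}r^{-2}V$. By \eqref{embed},
\begin{equation}\label{Esmall}
\|\chi(t/T)E\|_Y\lesssim_{r_0}T,\qquad\pa_t^j\big(\chi(t/T)E\big)\in Y\quad\text{for all }j.
\end{equation}
We parametrize $v$ and rewrite the equation by
\begin{equation}\label{chart}
v=v_0+w+\chi(r)(e^w-1-w),\qquad\mathcal P(w)=\frac{\mathcal Q(v)-E}{1+\chi(r)(e^w-1)}.
\end{equation}
For $r\le1$, we have $v=e^w$ and
\begin{equation}\label{Pinner}
\mathcal P(w)=i\pa_tw+\Delta_nw+(\pa_rw)^2+cr^{-2}\big(e^{(p-1)\Re w}-1\big).
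\end{equation}

\begin{proposition}[Outer solution]\label{propouter}
For $r_0$ large, there is a Lipschitz map $g\mapsto w$ from a neighborhood of $0$ in $Y$ to $X$, vanishing at $0$, such that $\mathcal P(w)=g$ for $|t|\le1$. If $\pa_t^jg\in Y$ for $j\le k+1$, then $\pa_t^jw\in X$ for $j\le k$.
\end{proposition}

\begin{proof}
\step1 Existence. Write $\mathcal P(w)=P_0w+\mathcal Vw+\mathcal N(w)$, where $\mathcal V=cr^{-2}(f'(v_0)-f'(1))$ and $\mathcal N$ vanishes to second order. By \eqref{G0}, it suffices to solve
\begin{equation}\label{fixed}
w=G_0\big(g-\eta\mathcal Vw-\eta\mathcal N(\eta w)\big).
\end{equation}
The potential $\mathcal V$ is supported in $r\ge r_0$, so
$$\|\eta\mathcal Vw\|_Y\lesssim\|w\|_X\int_{r_0}^\infty r^{-5/4}dr\lesssim r_0^{-1/4}\|w\|_X$$
with constants independent of $r_0$. We fix $r_0$ so that $G_0\eta\mathcal V$ has small norm on $X$.

We claim that $w\mapsto\eta\mathcal N(\eta w)$ is given near $0$ by a convergent power series from $X$ to $Y$. We apply \eqref{algebra} in three regions.
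\begin{itemize}
\item For $r\le1$, \eqref{Pinner} shows that $\mathcal N$ involves only $\Re w$ and $\pa_rw$. Its term of degree $j\ge2$ has $\|\cdot\|_r$ norm at most $r^{2\beta-2}(C\|w\|_X)^j$, and $r^{1-\beta}r^{2\beta-2}$ is integrable.
\item For $1\le r\le2$, $\mathcal N$ is an analytic function of $w,\bar w,\pa_rw$.
\item For $r\ge2$, $\mathcal N(w)$ is $cr^{-2}V^p$ times the Taylor remainder of $f$ at $1+\zeta_0$ in the direction $w/V$. The last term of the $X$ norm gives $\|\eta w/V\|_{\mathbb A}\lesssim\|w\|_X$. So the term of degree $j$ has $\|\cdot\|_r$ norm at most $r^{-2}V^{p-1}r^{\beta-1}(C\|w\|_X)^j$, which is integrable against $r^{7/4-\beta}$.
\end{itemize}
The claim follows, and the contraction principle solves \eqref{fixed} for $g$ small.

\step2 Regularity. We use the parameter trick of \cite{An}. For small $\tau$, the function $w(\cdot+\tau)$ is small in $X$. It solves \eqref{fixed} with $g$, $v_0$ and $\eta$ replaced by their translates, including the two occurrences of $\eta$ in $G_0$. The translated right hand side is a $\mathcal C^k$ function of $(\tau,w)$, and is a uniform contraction in $w$. By uniqueness and the implicit function theorem, $\tau\mapsto w(\cdot+\tau)$ is $\mathcal C^k$ with values in $X$.
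\end{proof}

\section{Construction of the approximate profile}\label{secapp}

Let $M=\frac d2+\frac14$. Note that $RV\approx r^{-M}$ at infinity, and that $M(p-1)>2$.

\begin{proposition}[Approximate profile]\label{propapp}
Let $\lam$ be $\nu$-admissible, with $\nu\ge\nu(d,p)$. There exist $T>0$, a real function $\theta$ on $\R$ and a radial function $U$ on $(0,T]\times\R^d$ such that, to all orders:

\smallskip\noindent{\em (i) Error:} $\theta\in\mathcal C^k_b(\R)$, and $\Psi=i\pa_tU+\Delta U+f(U)$ is supported in $r\le1$ and is $O(\lam^\infty)$.

\smallskip\noindent{\em (ii) Interior bounds:} for $r\le1$, $U=Q_\lam e^{i\theta+\zeta}$ with $|\pa_t^j\nabla^l\zeta|\lesssim\rho^{\beta-l}$ for $j+l\le k$.

\smallskip\noindent{\em (iii) Exterior bounds:} for $r\ge1$, $|U|\gtrsim r^{-M}$ and $|\pa_t^j\nabla^lU|\lesssim r^{-M}$ for $j+l\le k$.
\end{proposition}

\begin{proof}
Set $r_*=\sqrt\lam$ and $\delta=\frac\beta{4(J+2)}$, and assume $\nu\ge1/\delta$. Let $\mathcal B$ be the set of real $1$-Lipschitz functions on $\R$ which are bounded by $1$. It is convex, and compact for locally uniform convergence.

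\step1 Smoothing the phase. Fix a real Schwartz function $\varphi$ with integral $1$ whose other moments all vanish. For $\theta\in\mathcal B$, let
$$\vartheta(t)=\int\theta\big(t-\lam(t)^\delta\tau\big)\varphi(\tau)d\tau.$$
If $\theta\in\mathcal C^k_b$, the usual bounds for mollifiers and \eqref{law} give
\begin{equation}\label{mollif}
|\pa_t^j\vartheta|\lesssim\lam^{-\delta(j-k)_+-j/\nu}\quad(j\ge0),\qquad|\pa_t^j(\theta-\vartheta)|\lesssim\lam^{\delta(k-j)-j/\nu}\quad(j\le k).
\end{equation}
Accordingly, let $S^a_k$ be the class of smooth functions on $\{r\le8r_*\}$ such that
$$|\pa_t^j\nabla^lF|\lesssim\lam^{a-\delta(j-k)_+-j/\nu}\rho^{-l}\qquad\text{for all }j,l.$$
We have $S^a_kS^b_k\subset S^{a+b}_k$ and $\pa_tS^a_k\subset S^{a-2\delta}_k$. Also $\rho^2\in S^1_k$, $\rho^2Q_\lam^{p-1}\in S^0_k$, and $\vartheta',\pa_t\log Q_\lam\in S^{-2\delta}_k$. The class is unchanged if $\pa_t$ is taken at fixed $y$, and in that variable $\lam^2\mathcal A_\lam$ does not depend on $t$. So Lemma \ref{lemvolterra} (ii) gives
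$$\mathcal A_\lam^{-1}S^a_k\subset\rho^2S^a_k.$$
In steps 2 and 3 we assume $\theta\in\mathcal B\cap\mathcal C_b^k$. For $k=0$ all bounds are uniform on $\mathcal B$.

\step2 The inner solution. The function $Q_\lam e^{i\vartheta+h}$ solves \eqref{nls} if and only if $\mathcal A_\lam h=\mathcal F(h)$, where
$$\mathcal F(h)=\vartheta'-i\pa_t\log Q_\lam-i\pa_th-\nabla h\cdot\nabla h-Q_\lam^{p-1}\big(e^{(p-1)\Re h}-1-(p-1)\Re h\big).$$
If $h,\tilde h\in\rho^2S_k^{-2\delta}$ and $h-\tilde h\in\rho^2S^a_k$, then $\mathcal F(h)-\mathcal F(\tilde h)\in S^{a+1-2\delta}_k\subset S_k^{a+1/2}$. So the iterates $h_0=0$, $h_{j+1}=\mathcal A_\lam^{-1}\mathcal F(h_j)$ satisfy $h_{j+1}-h_j\in\rho^2S_k^{j/2-2\delta}$. We sum them by Borel's method:
$$h=\sum_{j\ge0}\chi(\lam/\lam_j)(h_{j+1}-h_j).$$
We choose $\lam_j\downarrow0$ so that, for $j\ge1$ and all $\theta\in\mathcal B$, the derivatives of order at most $j$ of the $j$-th term are bounded by $2^{-j}\lam^{j/4}$, when measured with $\lam^{2\delta}\pa_t$ and $\rho\nabla$. This choice uses only $k=0$ and $\nu=1/\delta$. For any given seminorm a far enough tail of the series is then negligible, so $h-h_j\in\rho^2S_k^{j/2-2\delta}$ for all $j$. Hence
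\begin{equation}\label{inner}
h\in\rho^2S^{-2\delta}_k,\qquad\mathcal A_\lam h-\mathcal F(h)=O(\lam^\infty).
\end{equation}

\step3 The source. For $r\le8r_*$, let
$$W=i\vartheta+\big(1-\chi(r/r_*)\big)\big(\log(Q_\lam/R)+h\big).$$
By \eqref{tail} and \eqref{inner}, $W-i\vartheta$ belongs to $S_k^{2\beta}$, and it is supported in $r\ge r_*$. So \eqref{Pinner} gives $\mathcal P(W)\in S^{2\beta-1}_k$. For $r\ge2r_*$, we have $Re^W=Q_\lam e^{i\vartheta+h}$, and therefore $\mathcal P(W)=O(\lam^\infty)$ there. For $T$ small, define
$$\mathcal S[\theta]=\chi\big(\lam(t)/\lam(T)\big)\,\chi(r/4r_*)\,\mathcal P(W)\quad\text{for }t>0,\qquad\mathcal S[\theta]=0\quad\text{for }t\le0.$$
On the support of $\mathcal S$ we have $r\le8\sqrt\lam$. Thus, for fixed $r>0$, $\mathcal S$ is smooth in $t\in\R$, and uniformly in $T$
\begin{equation}\label{source}
|\pa_t^j\mathcal S|\lesssim r^{2\beta-2}\lam^{\beta-\delta(j-k)_+-j/\nu}.
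\end{equation}
Taking $k=0$ and $j\le J$, and using \eqref{embed}, we find $\|\mathcal S[\theta]\|_Y\lesssim\lam(T)^{\beta/2}$ uniformly on $\mathcal B$.

\step4 Choice of the phase. Let $w[\theta]$ be the solution given by Proposition \ref{propouter} for
$$g=\mathcal S[\theta]-\chi(t/T)E.$$
By \eqref{Esmall} and step 3, $\|g\|_Y\to0$ as $T\to0$. For $T$ small, $\theta\mapsto\Im w[\theta](\cdot,0)$ therefore maps $\mathcal B$ into itself.

This map is continuous. Indeed, if $\theta_l\to\theta$ in $\mathcal B$, then $\vartheta_l\to\vartheta$ in $\mathcal C^\infty_{\rm loc}(t>0)$. For fixed $r>0$, only finitely many terms of the Borel sum contribute to $\mathcal S$, so $\mathcal S[\theta_l](\cdot,r)$ converges in $\mathcal C^J$. Dominated convergence and \eqref{source} give convergence in $Y$. By the Schauder--Tychonoff theorem there is a fixed point. We now fix it, so that $w=w[\theta]$ satisfies $w(t,0)=i\theta(t)$.

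Suppose that $\theta\in\mathcal C_b^k$. For $j\le k+2+J$, the exponent of $\lam$ in \eqref{source} is at least $\frac34\beta-j/\nu$, which is positive for $\nu\ge\nu(k)$. Then $\pa_t^jg\in Y$ for $j\le k+2$. Proposition \ref{propouter} gives $\pa_t^jw\in X$ for $j\le k+1$, and in particular $\theta\in\mathcal C_b^{k+1}$. By induction and \eqref{mollif}, we obtain to all orders
\begin{equation}\label{smooth}
\pa_t^kw\in X,\qquad\theta\in\mathcal C^k_b,\qquad\theta-\vartheta=O(\lam^\infty).
\end{equation}

\step5 Matching. For $0<t\le T$ and $r\le4r_*$, we have $\mathcal P(w)=\mathcal P(W)$. By \eqref{Pinner}, $e=w-W-i(\theta-\vartheta)$ solves
\begin{equation}\label{match}
\Delta_ne+Kr^{-2}\Re e=-i\pa_te+(\theta-\vartheta)'-r^{-2}\big(\Gamma_1\,r\pa_re+\Gamma_2\Re e\big).
\end{equation}
Here $\Gamma_1=r\pa_r(w+W)$, and $\Gamma_2$ is a smooth function of $(\Re w,\Re W)$ which vanishes at the origin. By \eqref{smooth} and step 3, the functions $e$, $r\pa_re$, $\Gamma_1$, $\Gamma_2$ and their time derivatives are $O(r^\beta)$ to all orders. In particular
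$$D_j(t)=\sum_{i\le j}\sup_{r\le4r_*}r^{-\beta}\big(|\pa_t^ie|+|r\pa_r\pa_t^ie|\big)\lesssim1.$$
Differentiating \eqref{match} in time and applying Lemma \ref{lemvolterra} (i), we get
$$D_j\lesssim\lam D_{j+1}+r_*^\beta D_j+\lam^k$$
to all orders. The middle term is absorbed for small $t$, and iteration gives $D_j\lesssim\lam^k$ to all orders. The equation then controls the radial derivatives, so that
\begin{equation}\label{matched}
w-W=O(\lam^\infty)\qquad\text{for }2r_*\le r\le4r_*.
\end{equation}

\step6 Conclusion. With $v$ given by \eqref{chart}, we define
$$U=\begin{cases}Q_\lam e^{i\vartheta+h}&\text{for }r\le2r_*,\\ R\exp\big(w+\chi(r/2r_*)(W-w)\big)&\text{for }2r_*\le r\le4r_*,\\ Rv&\text{for }r\ge4r_*.\end{cases}$$
For $t\le T$ and $r\ge8r_*$, we have $\mathcal Q(v)=0$, so $\Psi=0$. For $r\le8r_*$, $\Psi=O(\lam^\infty)$ by \eqref{inner}, \eqref{matched} and step 3. This proves (i).

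For $r\le4r_*$, $\zeta=h+O(\lam^\infty)$, and (ii) follows from \eqref{inner}. For $4r_*\le r\le1$, we have $\zeta=w-i\theta-\log(Q_\lam/R)$. The last term is handled by \eqref{tail}, since $(\lam/r)^{4\beta}\le\lam^\beta r^\beta$ there. The cases $l\le1$ for $w-i\theta$ are contained in \eqref{smooth}, and higher values of $l$ follow from the equation $\mathcal P(w)=\mathcal S$.

For $r\ge1$, the last term of the $X$ norm gives $|\pa_t^jw|\lesssim V$, and $|w|\le V/4$ if $T$ is small. The equation, used on intervals of unit length, gives the same upper bound for the radial derivatives. This proves (iii).
\end{proof}

\section{The Carleman estimate}\label{seccarl}

Identify $\phi=\phi_1+i\phi_2$ with $(\phi_1,\phi_2)$, and set $H=L_-+1$. The linearized operator around $U$ is
$$\mathbb L=i\pa_t+\Delta+f'(U)=e^{i\theta}(i\pa_t-\mathcal L)e^{-i\theta},\qquad\mathcal L=\begin{pmatrix}L_+&0\\0&H\end{pmatrix}+\W,$$
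where $\W=\theta'+f'(Q_\lam)-f'(e^{-i\theta}U)-{\rm diag}(0,1)$ is a symmetric matrix. By Proposition \ref{propapp},
\begin{equation}\label{W}
|\W|+\sigma|\pa_t\W|+\min(r,1)|\nabla\W|\lesssim1+\rho^{\beta-2}.
\end{equation}
We consider weights $e^{\Phi(t)}$ such that, for $t$ near $0$,
\begin{equation}\label{weight}
\Phi'=\kappa=\frac N\sigma,\qquad N_0\le N(t)\le\sigma^{-\beta/4},\qquad|\sigma N'|\le\frac N2.
\end{equation}
The model case is $e^\Phi=\lam^N$ with $N$ constant. Since $|\sigma'|\le1$, we have
\begin{equation}\label{cross}
\frac{\lam^2\kappa}{2\sigma}\le(\lam^2\kappa)'\le\frac{4\lam^2\kappa}\sigma.
\end{equation}
The lower bound is the crossing property described in the introduction. We also have $\kappa\to\infty$ and $\kappa\lam^2\to0$ as $t\to0$.

\begin{proposition}[Carleman estimate]\label{propcarl}
There are constants $N_0$ and $C_0$, depending only on $(d,p)$, such that for any weight \eqref{weight}, for $T$ small enough, and for all radial $\phi^0\in\mathcal C^\infty_c((0,T)\times\R^d)$,
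$$\int_0^T\lam^2e^{2\Phi}\|\phi^0\|^2dt\lesssim\int_0^T\lam^{-C_0}e^{2\Phi}\|(i\pa_t-\mathcal L)\phi^0\|_{H^1}^2dt.$$
\end{proposition}

\begin{proof}
\step1 Setting. Let $\phi=e^\Phi\phi^0$, $g=e^\Phi(i\pa_t-\mathcal L)\phi^0$ and $e=\W\phi+g$. Then
\begin{equation}\label{sys}
(\pa_t-\kappa)\phi_1=H\phi_2+e_2,\qquad(\pa_t-\kappa)\phi_2=-L_+\phi_1-e_1.
\end{equation}
By Lemma \ref{lemQ}, the norms $\|a\|_H^2=\la Ha,a\ra$ and $\|a\|_*^2=\la H^{-1}a,a\ra$ are equivalent to those of $H^1$ and $H^{-1}$, uniformly in $\lam$. Define
$$v=\phi_2+\kappa H^{-1}\phi_1,\qquad\text{so that}\qquad\pa_t\phi_1=Hv+e_2.$$
With $\varpi=\min(1,\sqrt\kappa\rho)^\beta$, set
$$\E_0=\kappa^2\|\phi_1\|_*^2+\|v\|_H^2,\qquad\E=\E_0+\kappa\|\phi\|^2+\int\varpi\Big(|\nabla\phi_1|^2+\frac{\phi_1^2}{r^2}\Big).$$
Note that $\|\phi_2\|_H^2\le2\E_0$ and $\|\phi\|_{H^1}^2\lesssim\lam^{-1}\E$. For a function $F$ of time we write
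$$[F]=\int_0^T\lam^2\sigma^{-1}F\,dt,\qquad\text{so that}\qquad[\pa_tF]=-[(2-\sigma')\sigma^{-1}F].$$
The symbol $\Err$ denotes any quantity bounded by
$$o_{T\to0}(1)\,[\E]+C\int_0^T\lam^{-C_0}\|g\|_{H^1}^2dt.$$
Outside $\Err$, all constants in this proof depend only on $(d,p)$.

Splitting at $\rho=\kappa^{-1/2}$ gives $\int(1+\rho^{\beta-2})|\phi|^2\lesssim\kappa^{-\beta/2}\E$. Let $e^\flat=\|\min(r,1)e\|$, so that $\|e\|_*\lesssim e^\flat$ by Hardy's inequality. Since $N\kappa^{-\beta/2}\le\sigma^{\beta/4}\to0$, \eqref{W} yields
\begin{equation}\label{pert}
\Big[\int(1+\rho^{\beta-2})|\phi|^2+\int|e||\phi|+N(e^\flat)^2+e^\flat\E^{1/2}\Big]=\Err.
\end{equation}

Call $\psi(t,r)$ a \emph{cutoff} if $(r\pa_r)^j\psi$ and $\sigma\pa_t(r\pa_r)^j\psi$ are bounded for $j\le3$. Differentiating $\la\psi^2\phi_1,\phi_2\ra$ along \eqref{sys}, we obtain the virial identity
\begin{equation}\label{virial}
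[\la L_+\phi_1,\psi^2\phi_1\ra]=[\la H\phi_2,\psi^2\phi_2\ra]+[\kappa\la\psi_1\phi_1,\phi_2\ra]+\Err\lesssim[\E_0]+\Err.
\end{equation}
Here $\psi_1$ is supported in ${\rm supp}\,\psi$ and satisfies $|\psi_1|+|r\pa_r\psi_1|\lesssim1$. We will also use
\begin{equation}\label{ims}
\la L_+\phi_1,\psi^2\phi_1\ra\ge\|\nabla(\psi\phi_1)\|^2-C\int\big(|\nabla\psi|^2+\rho^{-2}\psi^2\big)\phi_1^2.
\end{equation}

\step2 The zone $r\ge\kappa^{-1/2}$. Take $\psi=\frac{\kappa r^2}{1+\kappa r^2}$ and let $I=\kappa\la\psi\phi_1,\phi_1\ra$. The last integral in \eqref{ims} is $O(I)$. By duality,
$$I\le\E_0^{1/2}\|\psi\phi_1\|_H\lesssim\E_0^{1/2}\big(\|\nabla(\psi\phi_1)\|+I^{1/2}\big).$$
So \eqref{virial} gives $[\|\nabla(\psi\phi_1)\|^2+I]\lesssim[\E_0]+\Err$. In particular,
\begin{equation}\label{zone}
\big[\mathcal G+\kappa^2\|r\phi_1\|^2_{L^2(r\le2\kappa^{-1/2})}\big]\lesssim[\E_0]+\Err,\qquad\mathcal G=\int_{r\ge\kappa^{-1/2}}\Big(|\nabla\phi|^2+\frac{|\phi|^2}{r^2}\Big).
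\end{equation}

Next let $\ell=N^{1/4}\kappa^{-1/2}$, and take $\psi=1-\chi(r/\ell_0)$ with $\ell_0=\kappa^{-1/2}$ or $\ell_0=\ell/8$. For $N_0$ large, $\kappa^{-1/2}\le\ell_0\le\sqrt\sigma$. By \eqref{sys},
\begin{align*}
\tfrac12\pa_t\|\psi\phi\|^2={}&\kappa\|\psi\phi\|^2+\int\psi\,\pa_t\psi\,|\phi|^2+\int\nabla\psi^2\cdot(\phi_1\nabla\phi_2-\phi_2\nabla\phi_1)\\
&+\int\big(1+(p-1)Q_\lam^{p-1}\big)\psi^2\phi_1\phi_2+O\Big(\int|e||\phi|\Big).
\end{align*}
Apart from terms covered by \eqref{pert}, the integrals are $O(\ell_0^{-1}\|\psi\phi\|\,\mathcal G^{1/2})$. Since $\kappa\sigma\ge N_0$ is large, we get
\begin{equation}\label{mass}
[\kappa\|\psi\phi\|^2]\lesssim[(\kappa\ell_0^2)^{-1}\mathcal G]+\Err.
\end{equation}

\step3 The zone $r\le\kappa^{-1/2}$. We claim that
\begin{equation}\label{full}
[\E]\lesssim[\E_0]+\Err.
\end{equation}
For $r\le2\kappa^{-1/2}$ we have $\kappa\lesssim\varpi r^{-2}$. In view of \eqref{zone}, of \eqref{mass} with $\ell_0=\kappa^{-1/2}$, and of Hardy's inequality for $\phi_2$, it remains to bound the last term of $\E$ on $r\le\kappa^{-1/2}$. If ${\rm Discr}>0$, this follows from Lemma \ref{lemQ} and \eqref{virial} with $\psi=1$.

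Assume ${\rm Discr}\le0$. We use a functional of the type introduced by Kato \cite{Kato}. Let $\varphi=r^{\frac{d-2}2}\phi_1$ and $F=r^{\frac{d+2}2}L_+\phi_1$. By \eqref{tail},
$$(r\pa_r)^2\varphi=\big(\tfrac14{\rm Discr}+O(\la y\ra^{-\beta})\big)\varphi-F.$$
Hence $\mathcal K=(r\pa_r\varphi)^2+\frac14(\beta^2-{\rm Discr})\varphi^2$ satisfies, for some constant $C_1\ge1$,
$$r\pa_r\mathcal K\ge-\big(\tfrac\beta2+C_1\la y\ra^{-\beta}\big)\mathcal K-2F\,r\pa_r\varphi.$$
Introduce the weight
$$\mu=(\sqrt\kappa\,r)^\beta\exp\Big(-C_1\int_y^\infty\frac{dy'}{y'\la y'\ra^\beta}\Big),\qquad\text{so that}\qquad r\pa_r(\mu\mathcal K)\ge\tfrac\beta2\mu\mathcal K-2\mu F\,r\pa_r\varphi.$$
For $r\le2\kappa^{-1/2}$ we have $\mu\lesssim\varpi$, and $\mu\approx_a\varpi$ if moreover $y\ge a>0$. The function $\tilde\mu=\mu\chi(\sqrt\kappa\,r)$ is a cutoff. We multiply the last inequality by $\chi(\sqrt\kappa\,r)$ and integrate against $dr/r$:
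\begin{equation}\label{kato}
\int\tilde\mu\Big(|\nabla\phi_1|^2+\frac{\phi_1^2}{r^2}\Big)\le C\la L_+\phi_1,\mathcal M\phi_1\ra+C\mathcal G,\qquad\mathcal M=\tilde\mu\big(r\pa_r+\tfrac{d-2}2\big).
\end{equation}
We replace $L_+\phi_1$ using \eqref{sys}, integrate by parts in time, and use \eqref{sys} again:
$$[\la L_+\phi_1,\mathcal M\phi_1\ra]=[\la\phi_2,\mathcal MH\phi_2\ra]+[\kappa\la\phi_2,\mathcal M_1\phi_1\ra]+[\la\phi_2,\mathcal Me_2\ra-\la e_1,\mathcal M\phi_1\ra].$$
Here $\mathcal M_1$ has the same form as $\mathcal M$. The first term is $O([\|\phi_2\|_H^2])$, because its third order part is a total derivative. The second is at most $C[\kappa\|\phi_2\|_H\|r\phi_1\|_{L^2(r\le2\kappa^{-1/2})}]$, which is controlled by \eqref{zone}. The third is $O([e^\flat\E^{1/2}])=\Err$. So \eqref{kato} gives the required bound on $\{y\ge a\}$, for any fixed $a>0$.

Finally, take $\psi=(\sqrt\kappa\,\lam)^{\beta/2}\chi(y)$ in \eqref{virial} and \eqref{ims}. By Hardy's inequality, the region $y\le a$ contributes at most $Ca^2\|\nabla(\psi\phi_1)\|^2$ to the last integral in \eqref{ims}. This is absorbed if $a$ is small. The region $a\le y\le2$ has just been controlled. This bounds $[\|\nabla(\psi\phi_1)\|^2]$, and \eqref{full} follows.

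\step4 Gain in the zone $r\ge\ell$. By \eqref{mass} with $\ell_0=\ell/8$,
$$[\kappa\|\phi\|^2_{L^2(r\ge\ell/4)}]\lesssim N_0^{-1/2}[\E_0]+\Err.$$
Let $\psi=1-\chi(4r/\ell)$. Testing $H\phi_2=Hv-\kappa\phi_1$ against $\psi^2\phi_2$ gives
$$\|\psi\phi_2\|_H^2\lesssim\|v\|_H^2+\kappa\|\phi\|^2_{L^2(r\ge\ell/4)}.$$
The equality in \eqref{virial}, together with \eqref{ims}, transfers this bound to $\nabla(\psi\phi_1)$. Therefore
\begin{equation}\label{far}
[\mathcal G_\ell]\lesssim[\|v\|_H^2]+N_0^{-1/2}[\E_0]+\Err,\qquad\mathcal G_\ell=\int_{r\ge\ell}\Big(|\nabla\phi|^2+\frac{|\phi|^2}{r^2}\Big).
\end{equation}

\step5 The mixed energy/Morawetz identity. Let
$$\Lambda_\ell=\chi(r/\ell)\,x\cdot\nabla+\tfrac12{\rm div}\big(\chi(r/\ell)x\big),\qquad Z=\pa_t+\sigma^{-1}\Lambda_\ell.$$
The operator $\Lambda_\ell$ is skew-symmetric. For a symmetric operator $L(t)$, write
$$B_L=2L+\sigma\pa_tL+\Lambda_\ell L-L\Lambda_\ell.$$
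By scaling, $B_{L_\pm}$ would vanish without the cutoff in $\Lambda_\ell$. Therefore
\begin{equation}\label{B}
|\la B_{L_\pm}a,a\ra|\lesssim\int_{r\ge\ell}\Big(|\nabla a|^2+\frac{a^2}{r^2}\Big).
\end{equation}
Moreover $B_H=B_{L_-}+2$, and $B_\W$ is a potential bounded as in \eqref{W}.

Pairing the equation with $Z\phi$ gives
\begin{equation}\label{pair}
\la\mathcal L\phi+g,Z\phi\ra=\la(\pa_t-\kappa)\phi_1,Z\phi_2\ra-\la(\pa_t-\kappa)\phi_2,Z\phi_1\ra.
\end{equation}
We integrate this against $\lam^2dt$, and start with the left hand side. By \eqref{sys}, $|\la g,Z\phi\ra|\lesssim\lam^{-C}\|g\|_{H^1}\|\phi\|_{H^1}$, so this term contributes $\Err$. By \eqref{B} and \eqref{pert},
$$\int\lam^2\la\mathcal L\phi,Z\phi\ra dt=-\tfrac12[\la B_{\mathcal L}\phi,\phi\ra]=O([\mathcal G_\ell])+\Err.$$

The right hand side of \eqref{pair} equals
$$\sigma^{-1}\big(\pa_t\la\phi_1,\Lambda_\ell\phi_2\ra-\la\phi_1,(\pa_t\Lambda_\ell)\phi_2\ra\big)-\kappa\,\pa_t\la\phi_1,\phi_2\ra+2\kappa\la\phi_2,Z\phi_1\ra.$$
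We have $|\la\phi_1,\Lambda_\ell a\ra|\lesssim\ell\|\phi_1\|\|a\|_H\lesssim N^{1/4}\kappa^{-1}\E^{1/2}\|a\|_H$, and likewise for $\sigma\pa_t\Lambda_\ell$. So the first group contributes $O([N^{-3/4}\E])$. In the other two terms we substitute $\phi_2=v-\kappa b$, where $b=H^{-1}\phi_1$. First,
$$-\int\lam^2\kappa\,\pa_t\la\phi_1,\phi_2\ra dt=-\int\kappa(\lam^2\kappa)'\|\phi_1\|_*^2dt+O\big([\E_0^{1/2}\|v\|_H]\big).$$
Second, since $Z\phi_1=Hv+e_2+\sigma^{-1}\Lambda_\ell\phi_1$,
$$2\int\lam^2\kappa\la v,Z\phi_1\ra dt=2[N\|v\|_H^2]+O\big([Ne^\flat\|v\|_H+N^{1/4}\E^{1/2}\|v\|_H]\big).$$
Third, $\la b,Z\phi_1\ra=\frac12\pa_t\|\phi_1\|_*^2-\sigma^{-1}\|\phi_1\|_*^2+\frac1{2\sigma}\la B_Hb,b\ra$, and so
$$-2\int\lam^2\kappa^2\la b,Z\phi_1\ra dt=2\int\kappa(\lam^2\kappa)'\|\phi_1\|_*^2dt-[\la B_H\kappa b,\kappa b\ra].$$
Since $\kappa b=v-\phi_2$, the last bracket is $O([\|v\|_H^2+\mathcal G_\ell])+\Err$.

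We add these identities, and use \eqref{cross}, \eqref{pert} and Young's inequality:
$$\big[\kappa^2\|\phi_1\|_*^2+N\|v\|_H^2\big]\lesssim[\|v\|_H^2+\mathcal G_\ell]+N_0^{-1/2}[\E]+\Err.$$
Insert \eqref{far} and \eqref{full}, and take $N_0$ large. This gives $[\E]\lesssim\Err$. For $T$ small, we conclude that $[\E]\lesssim\int\lam^{-C_0}\|g\|_{H^1}^2dt$, which implies the proposition.
\end{proof}

\section{Closing the argument and proof of Theorem \ref{main}}\label{secend}

Let $\|a\|_{\Sigma^k}=\|a\|_{H^k}+\|\la x\ra^ka\|$. Consider the Duhamel integral
$$\tilde u(t)=-i\int_0^te^{i(t-t')\Delta}(F_1+F_2)dt',\qquad0\le t\le1.$$
We use two standard estimates, with time norms taken on $(0,t)$:
\begin{align}
\|\tilde u(t)\|_{\Sigma^k}&\lesssim\|F_1+F_2\|_{L^1\Sigma^k}&&(k\ge0),\label{energy}\\
\|\la x\ra^{-1}\tilde u\|_{L^2H^{k+1}}&\lesssim\|F_1\|_{L^1H^{k+1}}+\|\la x\ra F_2\|_{L^2H^k}&&(k\ge-1).\label{smoothing}
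\end{align}
The first also holds with $H^k$ in place of $\Sigma^k$. The second is the local smoothing effect \cite{KPV}. It follows by a Fourier transform in time from Agmon's bound \cite{Ag}, which says that $\la x\ra^{-1}(\Delta+z)^{-1}\la x\ra^{-1}$ is bounded from $L^2$ to $H^1$ uniformly for $|\Im z|=1$.

We choose the weight as follows. Let $\tau=-\log\lam$, let $N$ be a nondecreasing $\mathcal C^1$ function of $\tau\ge0$ with $N_\tau\le N/2$, and set $\Phi=-\int_0^\tau N$. Then $\Phi'=N/\sigma$ and
\begin{equation}\label{Phi}
\lam^{N(\tau)}\le e^\Phi\le\lam^{N(0)}.
\end{equation}
We assume that $N(0)\ge N_0$, and that $N\le\sigma^{-\beta/4}$ for small $t$. Then \eqref{weight} holds.

\subsection{Inverting the linearized flow}

\begin{lemma}[Right inverse]\label{lemright}
For each $k\ge0$ there is $C_k=C(k,d,p)$ with the following property. If $N(0)\ge C_k$, $\nu\ge\nu(k)$ and $T$ is small, there is a real linear map $F\mapsto\tilde u\in\mathcal C([0,T],\Sigma^k)$ on radial functions such that $\mathbb L\tilde u=F$ and, uniformly in $T$,
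$$\sup_{(0,T]}\lam^{C_k}e^{-\Phi}\|\tilde u\|_{\Sigma^k}\lesssim\|F\|_{k,\Phi}:=\sup_{(0,T]}\lam^{-1}e^{-\Phi}\|F\|_{\Sigma^k}.$$
\end{lemma}

\begin{proof}
Normalize $\|F\|_{k,\Phi}=1$. By Proposition \ref{propcarl}, the linear form
$$(i\pa_t-\mathcal L)\phi^0\mapsto\int\la e^{-i\theta}F,\phi^0\ra dt$$
is well defined and bounded on a subspace of $L^2(\lam^{-C_0}e^{2\Phi}dt,H^1)$. We apply the Riesz theorem on the closure of this subspace. Since $i\pa_t-\mathcal L$ is formally symmetric, we obtain a distributional solution of $\mathbb L\tilde u=F$, depending linearly on $F$, with
$$\int_0^T\lam^{C_0}e^{-2\Phi}\|\tilde u\|_{H^{-1}}^2dt\lesssim1.$$

Proposition \ref{propapp} and $M(p-1)>2$ give $|\nabla^lf'(U)|\lesssim\lam^{-2-l}\la x\ra^{-2}$. Hence, for $-1\le j\le k$,
\begin{equation}\label{pot}
\|\la x\ra f'(U)\tilde u\|_{H^j}\lesssim\lam^{-C}\|\la x\ra^{-1}\tilde u\|_{H^j}.
\end{equation}
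If $N(0)$ is large, it follows that $\tilde u$ extends continuously in $H^{-3}$ to $t=0$, with $\tilde u(0)=0$. So $\tilde u$ is the Duhamel integral with $F_1=F$ and $F_2=-f'(U)\tilde u$.

Suppose that $\|\la x\ra^{-1}\tilde u\|_{L^2((0,t),H^j)}\lesssim\lam^{-C}e^\Phi$ for all $t$. This is true for $j=-1$. Summing over the intervals on which $\lam$ doubles, we may insert a fixed negative power of $\lam$ in this norm at the cost of increasing $C$, as long as $C+1\le N(0)$. Then \eqref{smoothing} and \eqref{pot} give the same bound for $j+1$. We reach $j=k$ in this way. Finally, we apply \eqref{energy} in $\Sigma^0,\dots,\Sigma^k$ successively, using
$$\|f'(U)\tilde u\|_{\Sigma^j}\lesssim\lam^{-C}\big(\|\la x\ra^{-1}\tilde u\|_{H^j}+\|\tilde u\|_{\Sigma^{j-1}}\big),$$
where the last term is absent for $j=0$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

\step1 The exact solution. Fix $k\ge s_+$ so large that $\|\la x\ra^Ma\|_{L^\infty}\lesssim\|a\|_{\Sigma^k}$. The function $u=U+\tilde u$ solves \eqref{nls} if $\mathbb L\tilde u=-\Psi-\mathcal N_U(\tilde u)$, where
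$$\mathcal N_U(\tilde u)=f(U)\big(f(1+\tilde u/U)-1-f'(1)(\tilde u/U)\big).$$
Recall that $|U|\gtrsim\la x\ra^{-M}$, and that $f$ is smooth near $1$. Suppose that $\|\tilde u/U\|_{L^\infty}\le\frac12$. On a unit ball $B$ centered at $x_0$, Moser's inequality gives, to all orders in $j$,
\begin{equation}\label{moser}
\|\mathcal N_U(\tilde u)\|_{H^j(B)}\lesssim\lam^{-C(j)}\la x_0\ra^{-2}\|\la x\ra^M\tilde u\|_{L^\infty}\|\tilde u\|_{H^j(B)}.
\end{equation}
The same argument applies to differences. Summing over balls, for $j=0$ and $j=k$, we find
$$\|\mathcal N_U(\tilde u)-\mathcal N_U(\tilde u')\|_{\Sigma^k}\lesssim\lam^{-C}\big(\|\tilde u\|_{\Sigma^k}+\|\tilde u'\|_{\Sigma^k}\big)\|\tilde u-\tilde u'\|_{\Sigma^k}$$
for $\tilde u,\tilde u'$ small in $\Sigma^k$, with $C=C(k,d,p)$.

Take $N$ constant, large in terms of $(k,d,p)$. Then take $\nu_0$ so large that
\begin{equation}\label{Psi}
\|\Psi\|_{\Sigma^k}\lesssim\lam^{N+2}.
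\end{equation}
Let $\tilde u[F]$ be given by Lemma \ref{lemright}. For $T$ small, \eqref{Phi} shows that
$$F\mapsto-\Psi-\mathcal N_U(\tilde u[F])$$
is a contraction of the unit ball of $\|\cdot\|_{k,\Phi}$. Its fixed point gives a solution $u\in\mathcal C((0,T],H^{s_+})$ of \eqref{nls} with $\|u-U\|_{\Sigma^k}\lesssim\lam$.

\step2 Flat laws. If $\lam$ is flat, $\|\Psi\|_{\Sigma^k}$ decays faster than any power of $\lam$. We keep the same $k$ and $N(0)$, and let $N(\tau)\to\infty$ so slowly that \eqref{weight} and \eqref{Psi} still hold for small $t$. Step 1 is unchanged, and now $\|\tilde u\|_{\Sigma^k}\lesssim\lam^a$ for every $a$.

The function $\tilde u$ is the Duhamel integral with $F_1=-\Psi$ and $F_2=f(U)-f(U+\tilde u)$. By \eqref{pot} and \eqref{moser}, for every $j$,
$$\|\la x\ra F_2\|_{H^j}\lesssim\lam^{-C(j)}\|\la x\ra^{-1}\tilde u\|_{H^j}.$$
By induction, \eqref{smoothing} gives $\|\la x\ra^{-1}\tilde u\|_{L^2((0,t),H^j)}\lesssim\lam^a$ for all $j$ and $a$. Then \eqref{energy} gives $\|\tilde u(t)\|_{H^j}\lesssim\lam^a$. So $u\in\mathcal C((0,T],H^j)$ for every $j$.

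\step3 Asymptotics. Let $Q^\chi_\lam=\chi(2r)Q_\lam$. By Proposition \ref{propapp}, the derivatives of order $l$ of $U-e^{i\theta}Q_\lam^\chi$ are $O(\rho^{\beta-m-l})$ for $r\le1$ and $O(r^{-M})$ for $r\ge1$. A dyadic decomposition in $\rho$ gives
\begin{equation}\label{rad}
\|u-e^{i\theta}Q^\chi_\lam\|_{H^s}\lesssim1+\lam^{s_c+\beta/2-s}\qquad\text{for }0\le s\le s_+.
\end{equation}
We also have $\|u-e^{i\theta}Q_\lam\|_{L^\infty}\lesssim1+\lam^{\beta-m}$, which proves (i). The continuity of $\theta$ at $0$ proves (ii).

For $s>s_c$, $Q_\lam-Q^\chi_\lam$ is bounded in $\dot H^s$. So \eqref{rad} gives
$$\|\varepsilon\|_{\dot H^s}=\lam^{s-s_c}\|u-e^{i\theta}Q_\lam\|_{\dot H^s}\lesssim\lam^{s-s_c}+\lam^{\beta/2},$$
which is (iii). For $s<s_c$, $Q^\chi_\lam$ is bounded in $H^s$, and (iv) follows.

For (v), recall that $\hat R(\xi)=c'|\xi|^{m-d}$ with $c'\ne0$. By \eqref{tail}, the derivatives of order $l$ of $Q_\lam-R$ are $O(\lam^\beta r^{-m-\beta-l})$. Hence
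$$\widehat{Q_\lam^\chi}(\xi)=c'|\xi|^{m-d}\big(1+O(|\xi|^{-1}+(\lam|\xi|)^\beta)\big)\qquad\text{for }1\le|\xi|\le\lam^{-1}.$$
The other frequencies contribute $O(1)$ to the $\dot H^{s_c}$ norm, since $\|Q^\chi_\lam\|+\lam\|Q_\lam^\chi\|_{\dot H^{s_c+1}}\lesssim1$. Thus $\|Q^\chi_\lam\|_{\dot H^{s_c}}^2=C_*^2|\log\lam|+O(1)$, and (v) follows from \eqref{rad}.

The solution of Theorem \ref{main} is $\overline{u(T-t)}$, with $\gamma(t)=-\theta(T-t)$.\qed

\end{document}
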